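\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\zero}{\mathbf 0}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Arm}{Arm}

\title[Cutoff for the random-cluster model up to criticality]{Cutoff with a bounded window for the random-cluster model up to the critical point}
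\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the heat-bath (FK) dynamics of the random-cluster model on $(\Z/n\Z)^d$ with $d\ge2$ and $q>1$. Ganguly and Seo proved cutoff, with a window of size $O(\log\log n)$, when $p$ is sufficiently small. We prove that for every $p<p_c$ the mixing time equals $\frac{d}{2\lambda_\infty}\log n+O(1)$, where $\lambda_\infty$ is the spectral gap of the infinite-volume model. The same holds for $p>p_c$ under weak spatial mixing, and hence for every $p\ne p_c$ when $d=2$ or $q=2$. Inside the window, the worst-case distance to equilibrium lies between two error functions. For the subcritical dynamics started from the empty configuration we obtain the exact Gaussian limit profile.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

The FK-dynamics is the natural single-edge Markov chain for the random-cluster model. It is known to mix in logarithmic time throughout the subcritical phase, whereas cutoff has been proved only in a perturbative regime. This paper closes that gap and determines the mixing time up to an additive constant.

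\subsection{Random-cluster model}
Fix $d\ge2$, $q>1$ and $p\in(0,1)$. Let $E_n$ be the edge set of $(\Z/n\Z)^d$, and put $N=|E_n|=dn^d$ and $\Omega_n=\{0,1\}^{E_n}$. We identify a configuration with its set of open edges, and write $\zero$ and $\one$ for the empty and full configurations. The random-cluster measure is
\[
\mu(x)=\mu_n(x)\propto p^{|x|}(1-p)^{N-|x|}q^{k(x)},
\]
where $k(x)$ counts connected components. Given the other edges, $e$ is open with probability
\[
\pi_e(x)=\begin{cases}p&\text{if the endpoints of $e$ are joined in }x\setminus\{e\},\\
p^*:=\frac{p}{p+q(1-p)}&\text{otherwise.}\end{cases}
\]
This is an increasing function of $x$, bounded away from $0$ and $1$ (\emph{finite energy}). We write $p_c=p_c(q,d)$ for the critical point on $\Z^d$. See \cite{Gr} for background.

For a vertex $v$, the box $B_r(v)$ consists of the edges with both endpoints within $\ell^\infty$-distance $r$ of $v$. The base point of the edge $e=\{v,v+\mathbf e_i\}$ is $v$. We put $B_r(e)=B_r(v)$, and $|e-b|$ denotes the $\ell^\infty$-distance between the base points of $e$ and $b$. Let $\phi^1_B$ and $\phi^0_B$ be the wired and free measures on a box $B$ of $\Z^d$. \emph{Weak spatial mixing} means that for some $C,c>0$,
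\begin{equation}\label{wsm}\tag{WSM}
\phi^1_{B_r(e)}(e\text{ is open})-\phi^0_{B_r(e)}(e\text{ is open})\le Ce^{-cr}\qquad\text{for all }r\ge1.
\end{equation}
As surveyed in \cite[Section 1.1]{GhS}, this is known in each of the following cases:
\begin{itemize}
\item[(a)] $p<p_c$, for all $d$ and $q$ \cite{DRT};
\item[(b)] $p>p_c$ and $d=2$, by \cite{BD} and duality;
\item[(c)] $p>p_c$ and $q=2$ \cite{DGR};
\item[(d)] $p$ close enough to $1$, for all $d$ and $q$ \cite{GhS}.
\end{itemize}
Under \eqref{wsm} there is a unique infinite-volume measure $\phi$, and $\mu_n\to\phi$ locally.

\subsection{FK-dynamics}
In the FK-dynamics $(X_t)$, each edge $e$ is updated at rate one and is then open with probability $\pi_e$. The semigroup $P_t$ is reversible for $\mu$, with Dirichlet form
\[
\mathcal E_\mu(f)=\sum_e\mu\big[\pi_e(1-\pi_e)(\nabla_ef)^2\big],\qquad\nabla_ef(x)=f(x\cup\{e\})-f(x\setminus\{e\}).
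\]
Its spectral gap is $\lambda(n)=\inf_f\mathcal E_\mu(f)/\Var_\mu f$. The infinite-volume spectral gap is
\[
\lambda_\infty=\inf\big\{\mathcal E_\phi(f)/\Var_\phi f:\ f\text{ is nonconstant and depends on finitely many edges}\big\}.
\]

\subsection{Mixing times and cutoff}
Let
\[
d_n(x,t)=\|\bP_x(X_t\in\cdot)-\mu\|_{\rm TV},\qquad d_n(t)=\max_xd_n(x,t),\qquad t_{\rm mix}(\e)=\inf\{t:d_n(t)\le\e\}.
\]
There is \emph{cutoff with window $w_n$} if $w_n=o(t_{\rm mix}(1/4))$ and $t_{\rm mix}(\e)-t_{\rm mix}(1-\e)=O_\e(w_n)$ for all $\e\in(0,1)$. Recall that $\erf(u)=\frac2{\sqrt\pi}\int_0^ue^{-v^2}dv$.

\subsection{Main results}

\begin{thm}\label{tmain}
Let $d\ge2$ and $q>1$. Suppose that $p<p_c$, or that $p>p_c$ and \eqref{wsm} holds. Then $\lambda_\infty>0$. Put $t_n=\frac d{2\lambda_\infty}\log n$. There are constants $0<\kappa_-\le\kappa_+<\infty$ such that for every $s\in\mathbb R$,
\[
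\erf\big(\kappa_-e^{-\lambda_\infty s}\big)\le\liminf_{n\to\infty}d_n(t_n+s)\le\limsup_{n\to\infty}d_n(t_n+s)\le\erf\big(\kappa_+e^{-\lambda_\infty s}\big).
\]
In particular $t_{\rm mix}(\e)=\frac d{2\lambda_\infty}\log n+O_\e(1)$, so the FK-dynamics has cutoff with a bounded window.
\end{thm}

\begin{thm}\label{tprofile}
Let $d\ge2$, $q>1$ and $p<p_c$. There is a bounded sequence $(s_n)$ such that for every $s\in\mathbb R$,
\[
\lim_{n\to\infty}d_n(\zero,\,t_n+s_n+s)=\erf\big(e^{-\lambda_\infty s}\big).
\]
\end{thm}

Theorem \ref{tmain} is unconditional in cases (a)--(d). In particular it covers every $p\ne p_c$ if $d=2$ or $q=2$. Its two bounds show that the window cannot be $o(1)$. The critical point has to be excluded, since mixing there is exponentially slow for large $q$ \cite[Proposition B.1]{GhS}.

Two questions remain open. For $d\ge3$, $q\ne2$ and intermediate $p>p_c$, our result depends on \eqref{wsm}, which is conjectured in \cite{DGR}. Also, we do not prove that the worst-case distance has a limit profile.

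\subsection{Background and related work}
Blanca and Sinclair \cite{BS} proved optimal-order mixing in the plane for $p\ne p_c$. Harel and Spinka \cite{HS} extended an argument of Martinelli and Olivieri \cite{MO} to the random-cluster model, and Gheissari and Sinclair \cite{GhS} deduced that $t_{\rm mix}=O(\log n)$ on the torus under weak spatial mixing.

The closest earlier result is that of Ganguly and Seo \cite{GS}. They proved cutoff for $p<p_0(d)$, with $p_0(d)$ small, and by duality for $p$ near $1$ when $d=2$. Their window is $O(\log\log n)$, and their location is expressed through $\lim_n\lambda(n)$. They left open whether the window is bounded and whether this limit is the infinite-volume gap. Theorem \ref{tmain} and Proposition \ref{pgap} answer both questions and remove the smallness assumption.

For the Ising model on the torus, Lubetzky and Sly proved cutoff in \cite{LS1}. In \cite{LS2} they introduced information percolation and obtained a bounded window for all $\beta<\beta_c$, centered at a time defined by the decay of the magnetization. At sufficiently high temperature, Nam and Sly \cite{NS} proved cutoff for the Swendsen--Wang dynamics, and Sly and Yang \cite{SY} located the mixing time of the Potts Glauber dynamics up to $O(1)$. Pedrotti and Salez \cite{PS} bound the window of a general Markov process by a local Poincar\'e constant. Their criterion does not locate the mixing time, and we know of no verification of it for the FK-dynamics in the range treated here. The error-function profile goes back to the hypercube \cite{DGM}, which corresponds to $q=1$.

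\section{Idea of the proof and organization}

The hypotheses of Theorem \ref{tmain} are in force from now on, and $n$ is large. We write $\lambda=\lambda(n)$. The constants $C,c>0$ depend only on $d,p,q$ and may change from line to line. Norms and covariances of functions on $\Omega_n$ refer to $\mu$. A box in the torus is either all of $E_n$ or a copy of a box of $\Z^d$.

\subsection{Graphical construction}
Each edge $e$ carries an independent \emph{update sequence} $\xi_e$, namely a rate-one Poisson process on $\mathbb R$ with independent uniform marks in $[0,1]$. At an update with mark $U$, the edge is made open if $U\le\pi_e$ and closed otherwise. Let $\cF_0$ be generated by the updates up to time $0$.

Let $\Phi_{s,t}(x)$ be the result of applying the updates in $(s,t]$ to $x$. For a box $B$, define $\Phi^{B,+}_{s,t}(x)$ and $\Phi^{B,-}_{s,t}(x)$ in the same way, but with all edges outside $B$ held open, respectively closed. These two depend only on $x|_B$ and the updates in $B$. All these maps are increasing in $x$, and
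\begin{equation}\label{sandwich}
\Phi^{B,-}_{s,t}\le\Phi^{B',-}_{s,t}\le\Phi_{s,t}\le\Phi^{B',+}_{s,t}\le\Phi^{B,+}_{s,t}\qquad\text{for }B\subset B'.
\end{equation}
The chain started from $x$ is $X_t=\Phi_{0,t}(x)$. The stationary chain is $Y_t=\lim_{s\to-\infty}\Phi_{s,t}(x)$, which almost surely does not depend on $x$.

\subsection{The key ideas}
Let
\[
t_*=\frac{\log N}{2\lambda}.
\]
We show that mixing occurs at $t_*+O(1)$, without using information percolation or a log-Sobolev inequality. As in \cite{GS}, we begin with a burn-in period of constant length, after which the dynamics is nearly local. Domination by subcritical Bernoulli percolation is not available in our range of $p$, so this is done by coarse-graining. There are then three main steps.

\emph{Local relaxation.} Consider a box whose size is polynomial in $t$. Outside an event of superexponentially small probability, there is a time before $t^{3/4}$ at which $X$ and $Y$ differ in very few edges of the box. By finite energy, the law of $X$ at that time has density at most $e^{o(t)}$. Hence the box is within $e^{-\lambda t+o(t)}$ of equilibrium at time $t$. This estimate is too rough for a bounded window. It is only used on terms of second order, for which $e^{-2\lambda t+o(t)}$ is more than enough.

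\emph{The lower bound.} Let $\psi$ be an increasing, translation-invariant eigenfunction for the gap. For a distant edge to affect $\nabla_e\psi$, two separate disagreements have to survive. Using this, we show that $\psi$ behaves like a sum of $N$ local terms: its range is at least $c\sqrt N$ times its standard deviation. Wilson's method \cite{Wi} then applies.

\emph{The upper bound.} We write the law of $X_t$, up to a small error, as the law of $Y_t$ under a tilt of the update sequence by a product of small local factors. Reversing time projects this tilt onto $Y_t$ and yields a sum $W_t$ of local functions. We show that $W_{t+v}=P_vW_t$ up to higher-order terms, so that $\|W_t\|_2\le C\sqrt Ne^{-\lambda t}$ with no subexponential loss. Near $t_*$, the density of $X_t$ is asymptotically lognormal with parameter $\|W_t\|_2$.

\subsection{Organization of the article}
Sections \ref{sapriori} and \ref{sburn} contain the coupling and locality estimates. The three steps above occupy Sections \ref{slocal}, \ref{seigen} and \ref{sproduct}. Section \ref{smain} compares $\lambda(n)$ with $\lambda_\infty$ and proves the main theorems. Two geometric lemmas from Section \ref{sburn} are proved in the Appendix.

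\section{A priori bounds on coupling and the spectral gap}\label{sapriori}

Say that $e$ is \emph{$r$-coupled in $(s,t]$} if $\Phi^{B_r(e),+}_{s,t}(\one)$ and $\Phi^{B_r(e),-}_{s,t}(\zero)$ agree at $e$. By \eqref{sandwich}, their common value is then $Y_t(e)$, and it equals $\Phi_{s,t}(x)(e)$ for every $x$. Let $\theta(t,r)$ be the probability that $e$ is not $r$-coupled in $(0,t]$. It is nonincreasing in both variables. The next lemma is a continuous-time version of a result of \cite{MO,HS}, and we follow their argument.

\begin{lem}\label{lcouple}
For all $t\ge0$ and $r\ge1$, with $B=B_r(e)$,
\begin{align}
\bP\big(\Phi^{B,+}_{0,t}(Y_0)(e)\ne\Phi^{B,-}_{0,t}(Y_0)(e)\big)&\le Ce^{-cr},\label{eqloc}\\
\theta(t,r)&\le Ce^{-c\min(t,r)}.\label{theta}
\end{align}
\end{lem}

\begin{proof}
For \eqref{eqloc} we may assume $B\ne E_n$. The law of $Y_0|_B$ lies stochastically between $\phi^0_B$ and $\phi^1_B$, which are invariant for the two chains in \eqref{eqloc}. The chains are ordered, so \eqref{eqloc} follows from \eqref{wsm}.

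Suppose that $e$ is not $2r$-coupled in $(0,2t]$. If all edges of $B$ are $r$-coupled in $(0,t]$, the two extremal chains in $B_{2r}(e)$ agree with $Y_t$ on $B$ at time $t$. Then the event in \eqref{eqloc}, shifted by $t$, occurs. Otherwise some edge of $B$ is not $r$-coupled in $(0,t]$ and, independently, $e$ is not $r$-coupled in $(t,2t]$. Therefore
\[
\theta(2t,2r)\le C_1r^d\,\theta(t,r)^2+C_1e^{-c_1r},
\]
where we may assume that \eqref{wsm} also holds with the constants $C_1,c_1$. Put $r_k=2^kr_0$ and $\beta_k=2^{d+1}C_1r_k^d\,\theta(2^ku,r_k)$. If $r_0$ is a large constant, then $\beta_{k+1}\le\frac12\beta_k^2+\frac12e^{-c_1r_k/2}$. Since $\theta(\infty,r_0)\le C_1e^{-c_1r_0}$, we can choose a constant $u$ with $\beta_0\le e^{-c_1r_0/4}$. By induction $\beta_k\le e^{-c_1r_k/4}$ for all $k$, and monotonicity gives \eqref{theta}.
\end{proof}

\begin{cor}\label{cmix}
\begin{enumerate}
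\item $c\le\lambda\le1$.
\item Let $f,g$ be bounded by $1$ and depend on sets $A,A'$ at distance at least $r$. Then $|\Cov(f,P_vg)|\le C(|A|+|A'|)e^{-cr}$ for all $v\ge0$.
\item The joint law under $\mu$ of the restrictions to any family of sets at mutual distance at least $r$ is within $CNe^{-cr}$, in total variation, of the product of its marginals.
\end{enumerate}
\end{cor}

\begin{proof}
By \eqref{theta}, $d_n(t)\le CNe^{-ct}$ for all $t$, so $\lambda\ge c$. The test function $x(e)$ gives $\lambda\le1$. Also by \eqref{theta}, $Y_s(e)$ equals a function of the updates in $B_{r/3}(e)$, except with probability $Ce^{-cr}$. This gives (3). It also gives (2), because $\Cov(f,P_vg)=\Cov(f(Y_0),g(Y_v))$.
\end{proof}

\section{Burn-in and propagation of disagreements}\label{sburn}

Given a burn-in time $T_0$, define the random set
\[
I_s=\begin{cases}\{x:\ x\le\Phi_{s-T_0,s}(\one)\}&\text{if }p<p_c,\\
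\{x:\ \Phi_{s-T_0,s}(\zero)\le x\le\Phi_{s-T_0,s}(\one)\}&\text{if }p>p_c.\end{cases}
\]
It is an order interval, it is determined by the updates in $(s-T_0,s]$, and its law does not depend on $s$. By monotonicity,
\begin{equation}\label{Iprop}
Y_s\in I_s,\qquad\Phi_{s,t}(I_s)\subset I_t\ \text{ for }t\ge s,\qquad\Phi_{s,t}(\Omega_n)\subset I_t\ \text{ for }t\ge s+T_0.
\end{equation}

Let $\Arm_\ell(e)$ be the set of $x$ for which $\pi_e(x)$ is not determined by the restriction of $x$ to $B_\ell(e)$. It is empty if $B_\ell(e)=E_n$. Otherwise it is the event that, in $x\cap B_\ell(e)\setminus\{e\}$, the endpoints of $e$ are both joined to the boundary of the box but not to each other.

\begin{lem}\label{larm}
There is a constant $T_0$ such that $\bP(I_0\cap\Arm_\ell(e)\ne\emptyset)\le Ce^{-c\ell}$ for all $\ell\ge1$. In particular $\mu(\Arm_\ell(e))\le Ce^{-c\ell}$.
\end{lem}

We fix this $T_0$ for the rest of the paper.

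\begin{defn}
Let $\ell\ge1$ be an integer and $B=B_{\ell^{d+3}}(e)$. The pair $(x,e)$ is \emph{$\ell$-shielded} if the two chains $\Phi^{B,\pm}_{0,\cdot}(x)$ give the same value to $\pi_e$ at every update of $e$ in $(0,\ell]$. We write $\delta_\ell(x,e)$ for the probability that $(x,e)$ is not $\ell$-shielded.
\end{defn}

Being shielded depends only on $x|_B$ and the updates in $B$. Suppose it holds and $x'=x$ on $B$. Then by \eqref{sandwich} the chains $\Phi_{0,\cdot}(x')$ and $\Phi^{B,\pm}_{0,\cdot}(x)$ agree at $e$ throughout $[0,\ell]$, and they give the same value to $\pi_e$ at the updates of $e$.

\begin{lem}\label{lshield}
For all $\ell\ge1$, $\ \bP\big((x,e)\text{ is $\ell$-shielded for every }x\in I_0\big)\ge1-Ce^{-c\ell}$.
\end{lem}

Both lemmas are proved in the Appendix. Since $I_0$ is $\cF_0$-measurable, Lemma \ref{lshield} gives
\begin{equation}\label{delta}
\bE\max_{z\in I_0}\delta_\ell(z,e)\le Ce^{-c\ell}.
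\end{equation}
We measure the non-locality of the dynamics started from $z$ by
\[
J(z)=1+\sum_{\ell\ge1}e^{c_0\ell}\,\frac1N\sum_e\delta_\ell(z,e),
\]
where $c_0$ is half the constant $c$ in \eqref{delta}. Then
\begin{equation}\label{Jbound}
\bE\max_{z\in I_0}J(z)\le C.
\end{equation}
If $p<p_c$, then $\zero\in I_0$ always, so $J(\zero)\le C$.

\section{Local relaxation at the rate of the spectral gap}\label{slocal}

Let $t_0$ be a large constant, which will be increased finitely many times. To a time $t\ge t_0$ we attach
\begin{equation}\label{scales}
\ell=\lceil t^2\rceil,\qquad R=\ell^{d+3},\qquad\e_t=\exp(-\lambda t+5t^{3/4}),\qquad\eta_t=\exp(-t^{9/8}).
\end{equation}
A quantity is \emph{negligible} if it is at most $C\exp(-ct^{9/8})$ in absolute value. It stays negligible after multiplication by $e^{Ct}$. Put $\gamma=4d+13$, and let $\cL_t$ be the class of functions that are bounded by $1$ and depend only on a box of radius $t^\gamma$. The main result of this section is the following.

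\begin{thm}\label{tlocal}
Let $t\ge t_0$, and let $A$ be an event whose indicator is in $\cL_t$. Then for every $x\in\Omega_n$,
\[
|\bP_x(X_t\in A)-\mu(A)|\le\e_t\,\mu(A)+2\eta_t.
\]
\end{thm}

For $f\in\cL_t$ depending on $B_{t^\gamma}(e)$, set $Q=B_{t^\gamma+R}(e)$ and $f_v(y)=\bE f(\Phi^{Q,-}_{0,v}(y))$. The function $f_v$ depends only on $Q$. For $v\le2t$ we have $|P_vf(y)-f_v(y)|\le2\sum_{b\in B_{t^\gamma}(e)}\delta_\ell(y,b)$. Hence, by \eqref{delta},
\begin{equation}\label{fv}
\bE\max_{y\in I_0}|P_vf(y)-f_v(y)|\le e^{-ct^2}\qquad(0\le v\le2t).
\end{equation}
The next lemma takes the place of hypercontractivity.

\begin{lem}\label{lsmooth}
Let $t\ge t_0$, $T=t^{3/4}$, $f\in\cL_t$ and $0\le u\le t$. Then
\[
\|P_{T+u}f\|_\infty\le e^T\|P_uf\|_1+\eta_t.
\]
\end{lem}

\begin{proof}
Let $L=\lceil\log^2t\rceil$, $k'=\lceil\sqrt t\rceil$ and $k=d(4L+1)^dk'$. For $1\le j\le T/L$, let $S_j$ be the set of edges of $Q$ that are not $L$-coupled in $((j-1)L,jL]$. These sets are independent. If $|S_j|>k$, then $S_j$ contains $k'$ edges at mutual distance greater than $2L$. Hence
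\[
\bP(|S_j|>k)\le\big(|Q|\,\theta(L,L)\big)^{k'}\le e^{-k'}.
\]
Let $j_*$ be the first $j$ with $|S_j|\le k$. It fails to exist with probability at most $e^{-k'\lfloor T/L\rfloor}\le\eta_t/2$.

On $\{j_*=j\}$, the configurations $X_{jL}$ and $Y_{jL}$ differ in at most $k$ edges of $Q$. By finite energy, for every $y\in\{0,1\}^Q$,
\[
\bP_x\big(j_*=j,\ X_{jL}|_Q=y\big)\le(C|Q|)^k\,\bP(Y_0|_Q=y).
\]
Apply the Markov property at time $jL\ge T_0$ and put $v=T+u-jL$. Use \eqref{fv} and \eqref{Iprop} to pass from $P_vf$ to $f_v$ and back. This gives
\[
\big|\bE_x[f(X_{T+u});\,j_*=j]\big|\le(C|Q|)^k\big(\|P_vf\|_1+e^{-ct^2}\big)+e^{-ct^2}.
\]
Here $\|P_vf\|_1\le\|P_uf\|_1$ because $v\ge u$. Also $T(C|Q|)^k\le\exp(C\sqrt t\log^{2d+1}t)\le e^T$. Summing over $j$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tlocal}]
Let $f$ be the indicator of $A$ minus $\mu(A)$, so that $\|f\|_1\le2\mu(A)$. Apply Lemma \ref{lsmooth} with $u=t-T$, then the spectral gap, then Lemma \ref{lsmooth} with $u=0$. Since $\lambda\le1$,
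\[
\|P_tf\|_\infty\le e^Te^{-\lambda(t-2T)}\|P_Tf\|_2+\eta_t\le e^{3T-\lambda t}\big(2e^T\mu(A)+\eta_t\big)+\eta_t\le\e_t\mu(A)+2\eta_t.\qedhere
\]
\end{proof}

Let $\Delta_t$ be the set of edges at which $\Phi_{0,t}(\one)$ and $\Phi_{0,t}(\zero)$ differ. By symmetry, $m(t)=\bP(e\in\Delta_t)$ does not depend on $e$.

\begin{cor}\label{ctwo}
For $t\ge t_0$ we have $m(t)\le3\e_t$. If $|b-b'|>2R$, then $\bP(b,b'\in\Delta_t)\le C\e_t^2$.
\end{cor}

\begin{proof}
The first bound follows from Theorem \ref{tlocal}. For the second, condition on the states $x^0,x^1\in I_{T_0}$ of the two chains at time $T_0$. Put $\delta_b=\delta_\ell(x^0,b)+\delta_\ell(x^1,b)$. Let $D_b$ be the event that $\Phi^{B_R(b),-}_{T_0,t}(x^0)$ and $\Phi^{B_R(b),-}_{T_0,t}(x^1)$ differ at $b$. It coincides with $\{b\in\Delta_t\}$ up to conditional probability $\delta_b$, and the latter event has conditional probability at most $m(t-T_0)$. The events $D_b$ and $D_{b'}$ are conditionally independent. Hence
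\[
\bP(b,b'\in\Delta_t)\le m(t-T_0)^2+C\,\bE[\delta_b+\delta_{b'}],
\]
and the last term is negligible by \eqref{delta}.
\end{proof}

\section{The slowest eigenfunction and the lower bound}\label{seigen}

This section proves the following statement.

\begin{prop}\label{plower}
There are constants $M,s_0$ such that, for every large $n$, some $z\in\Omega_n$ satisfies $J(z)\le M$ and $d_n(z,t_*-s_0)\ge1/2$. If $p<p_c$, one can take $z=\zero$.
\end{prop}

There is a nonconstant, increasing, translation-invariant $\psi$ with $P_t\psi=e^{-\lambda t}\psi$. This is standard for monotone chains; see \cite{Na}. Indeed, increasing functions span all functions, so some increasing $f$ has a nonzero projection on the eigenspace of $\lambda$. This projection equals $\lim_te^{\lambda t}(P_tf-\mu(f))$, so it is increasing. Let $\psi$ be the sum of its translates. Then $\psi(\one)>\psi(\zero)$ and $\mu(\psi)=0$.

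Call $z$ \emph{admissible for $(e,s)$} if both $z\cup\{e\}$ and $z\setminus\{e\}$ lie in $I_s$. With the convention $\max\emptyset=0$, define
\begin{align*}
K_e(s)&=\max\{\nabla_e\psi(z):\ z\text{ admissible for }(e,s)\},\\
V_e^\rho(s)&=\max\{\nabla_e\psi(z)-\nabla_e\psi(z'):\ z\text{ admissible for }(e,s),\ z'\in\Omega_n,\ z'=z\text{ on }B_\rho(e)\},
\end{align*}
and
\[
K=\max_e\bE[K_e(0)^4]^{1/4},\qquad V(\rho)=\max_e\bE[V_e^\rho(0)^4]^{1/4}.
\]
We have $0\le V_e^\rho\le K_e$, and $V(\rho)=0$ for $\rho\ge n$. Also $K>0$, since $I_0=\Omega_n$ with positive probability. For $u\ge T_0$, the variables $K_e(u)$ and $V^\rho_e(u)$ are independent of $\cF_0$. Since $I_s$ is an order interval, opening one edge at a time gives
\begin{equation}\label{tele}
0\le\psi(x')-\psi(x)\le\sum_{b\in x'\setminus x}K_b(s)\qquad\text{for }x\le x'\text{ in }I_s.
\end{equation}

Given $e$, let $\ell_b$ be the largest integer with $\ell_b^{d+3}<|b-e|$, and put $\ell_b=0$ if $|b-e|=0$. If $(z,b)$ is $\ell_b$-shielded, then changing $z$ at $e$ has no effect on $b$ up to time $\ell_b$. So by Lemma \ref{lshield}, for every $\cF_0$-measurable $z\in I_0$,
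\begin{equation}\label{far}
\bP\big(\Phi_{0,u}(z\cup\{e\})(b)\ne\Phi_{0,u}(z\setminus\{e\})(b)\big)\le Ce^{-c\ell_b}\qquad\text{whenever }\ell_b\ge u>0.
\end{equation}

The key step is that $\nabla_e\psi$ is, to a fixed accuracy, determined near $e$.

\begin{lem}\label{lquasi}
There is a constant $\rho$ such that $V(\rho)\le K/2$.
\end{lem}

\begin{proof}
Put $\rho(u)=10u^{2d+6}$. We claim that for every large integer $u$,
\begin{equation}\label{Vrec}
V(\rho(u))\le e^{2u}\,V(\rho(u^2))+e^{-\lambda u/4}K.
\end{equation}
Granting this, take $u_j=u_0^{2^j}$ and iterate until $\rho(u_j)\ge n$. Since $u_0+\dots+u_{j-1}\le2\sqrt{u_j}$,
\[
V(\rho(u_0))\le K\sum_{j\ge0}\exp\big(4\sqrt{u_j}-\lambda u_j/4\big).
\]
This is at most $K/2$ when $u_0$ is a large constant.

To prove \eqref{Vrec}, fix $e$, and put $R=u^{2d+6}$ and $\rho'=\rho(u^2)$. Choose an $\cF_0$-measurable pair $z,z'$ attaining $V_e^{10R}(0)$. We work on the event that such a pair exists, since otherwise $V_e^{10R}(0)=0$. Let $z^\pm$ and $z'^\pm$ be these configurations with $e$ opened or closed. Let $Z^\pm,Z'^\pm\in I_u$ be their images under $\Phi_{0,u}$, and put $D=Z^+\setminus Z^-$. The eigenvalue equation gives
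\[
V_e^{10R}(0)=e^{\lambda u}\,\bE[\Gamma\mid\cF_0],\qquad\Gamma=\big(\psi(Z^+)-\psi(Z^-)\big)-\big(\psi(Z'^+)-\psi(Z'^-)\big).
\]
Let $\mathcal G$ be the event that $D\subset B_{2R}(e)$ and that $Z^\pm=Z'^\pm$ on $B_{\rho'+2R}(e)$.

On $\mathcal G$, open the edges of $D$ one at a time, both in $Z^-$ and in $Z'^-$. The first sequence stays in $I_u$ and ends at $Z^+$. The second ends below $Z'^+$. When $b$ is opened, the two current configurations agree on $B_{\rho'}(b)$. Hence $\Gamma\le\sum_{b\in B_{2R}(e)}V_b^{\rho'}(u)$ on $\mathcal G$. Off $\mathcal G$, we use $\psi(Z'^+)\ge\psi(Z'^-)$ and \eqref{tele} to get $\Gamma\le\sum_{b\in D}K_b(u)$. H\"older's inequality now yields
\begin{equation}\label{holder}
V_e^{10R}(0)\le e^{\lambda u}\Big(|B_{2R}(e)|\,V(\rho')+K\sum_b\bP(b\in D,\ \mathcal G^c\mid\cF_0)^{3/4}\Big).
\end{equation}

Let $\mathcal S$ be the event that, for every $x\in I_0$, the pair $(x,b)$ is $u^2$-shielded for all $b\in B_{8R}(e)$ and is $\ell_b$-shielded for all $b\notin B_{2R}(e)$. The latter edges have $\ell_b\ge u^2$, so $\bP(\mathcal S^c)\le e^{-cu^2}$ by Lemma \ref{lshield}. On $\mathcal S$ we have $D\subset B_{2R}(e)$, and $Z^\pm=Z'^\pm$ on $B_{8R}(e)$.

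Thus, on $\mathcal S\cap\mathcal G^c\cap\{b\in D\}$, the set $\Delta_u$ contains both $b\in B_{2R}(e)$ and some edge of $B_{\rho'+2R}(e)\setminus B_{8R}(e)$. Since $\Delta_u$ is independent of $\cF_0$, Corollary \ref{ctwo} gives
\[
\sum_b\bP(b\in D,\ \mathcal S\cap\mathcal G^c\mid\cF_0)^{3/4}\le u^C\e_u^{3/2}.
\]
The $L^4$-norm of $\bP(b\in D,\ \mathcal S^c\mid\cF_0)^{3/4}$ is at most $\bP(b\in D,\ \mathcal S^c)^{1/4}$. We bound this by $\bP(\mathcal S^c)^{1/4}$ for $b\in B_{2R}(e)$, and by \eqref{far} for the other edges. The sum over $b$ is at most $e^{-cu^2}$. Taking $L^4$-norms in \eqref{holder} gives
\[
V(10R)\le e^{2u}V(\rho')+Ke^{\lambda u}\big(u^C\e_u^{3/2}+e^{-cu^2}\big).
\]
This implies \eqref{Vrec} for large $u$.
\end{proof}

\begin{lem}\label{lpsi}
We have $\psi(\zero)\le-cKN$, and $\bE\max_{y\in I_0}(\nabla_e\psi(y))^2\le CK^2$ for every $e$.
\end{lem}

\begin{proof}
Take $\rho$ from Lemma \ref{lquasi} and an edge $e$ attaining $K$. Then $K_e(0)-V_e^\rho(0)\ge K/2$ with positive probability. Hence there is a pattern on $B_\rho(e)$ that forces $\nabla_e\psi\ge K/2$, whatever the configuration elsewhere. We may take $e$ open in this pattern.

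Choose $cN$ disjoint translates of $B_\rho(e)$. By finite energy, each of them shows the translated pattern with $\mu$-probability at least $c$. Closing the central edge of such a translate lowers $\psi$ by at least $K/2$ and does not affect the other translates. Since $\psi\ge\psi(\zero)$, we get $\mu(\psi)-\psi(\zero)\ge cKN$. This is the first claim.

For the second claim, let $y\in I_0$ attain the maximum. Let $D$ be the set of edges where $\Phi_{0,T_0}(y\cup\{e\})$ and $\Phi_{0,T_0}(y\setminus\{e\})$ differ. The eigenvalue equation, \eqref{tele} and H\"older's inequality give
\[
0\le\nabla_e\psi(y)\le e^{\lambda T_0}K\sum_b\bP(b\in D\mid\cF_0)^{3/4}.
\]
By \eqref{far}, the $L^4$-norm of the sum is at most $\sum_b\bP(b\in D)^{1/4}\le C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{plower}]
Let $t=t_*-s_0$. The constants below do not depend on $s_0$. Lemma \ref{lpsi} gives $\Var\psi=\mathcal E_\mu(\psi)/\lambda\le CK^2N$. The process $e^{\lambda v}\psi(X_v)$ is a martingale and each edge flips at rate at most one, so
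\[
\Var_z\psi(X_t)\le\int_0^te^{-2\lambda(t-v)}\sum_e\bE_z\big[(\nabla_e\psi(X_v))^2\big]\,dv.
\]
If $z\in I_0$ is $\cF_0$-measurable, then $X_v\in I_v$ for all $v$. By Lemma \ref{lpsi}, the right side then has mean at most $CK^2N$.

We claim that some $z$ satisfies
\begin{equation}\label{goodz}
\psi(z)\le-cKN,\qquad\Var_z\psi(X_t)\le CK^2N,\qquad J(z)\le C.
\end{equation}
For $p<p_c$ take $z=\zero\in I_0$. For $p>p_c$ consider $z=\Phi_{-T_0,0}(\zero)\in I_0$. Then $\bE\psi(z)=e^{-\lambda T_0}\psi(\zero)\le-cKN$. Comparing $z$ with $Y_0\ge z$ by \eqref{tele} gives $\bE\psi(z)^2\le CK^2N^2$. By the Paley--Zygmund inequality, the first condition in \eqref{goodz} holds with probability bounded below. By Markov's inequality and \eqref{Jbound}, the other two fail with smaller total probability if their constants are large. This proves the claim.

For this $z$ we have $\bE_z\psi(X_t)=e^{-\lambda t}\psi(z)\le-cK\sqrt Ne^{\lambda s_0}$, while $\mu(\psi)=0$. Both standard deviations are at most $CK\sqrt N$. Chebyshev's inequality finishes the proof once $s_0$ is large.
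\end{proof}

\section{Reduction to a product of local factors}\label{sproduct}

The main result of this section describes the distance to equilibrium from any state with bounded $J$.

\begin{thm}\label{tgauss}
There are numbers $\kappa_n(z)$, $z\in\Omega_n$, with $0\le\kappa_n(z)\le C\sqrt{J(z)}$ such that, for every $M\ge1$,
\[
\lim_{n\to\infty}\ \sup_{J(z)\le M,\ |s|\le M}\big|d_n(z,t_*+s)-\erf\big(\kappa_n(z)e^{-\lambda s}\big)\big|=0.
\]
\end{thm}

Section \ref{stilt} represents the law of $X_t$ by a tilt of the update sequence. Section \ref{sreverse} constructs $W_t$, and Section \ref{snorm} estimates its norm. These three parts apply to every $z$ and every $t\ge t_0$. Section \ref{sclt} specializes to $t=t_*+s$.

\subsection{Tilting the update sequence}\label{stilt}
Fix $z$ and $t\ge t_0$, and let $X_v=\Phi_{0,v}(z)$. Recall $\ell$ and $R$ from \eqref{scales}, and put
\[
\tau=t-\sqrt t,\qquad\e=2\e_\tau\le\exp(-\lambda t+6t^{3/4}).
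\]
We use the following local substitutes for $X_\tau$, $Y_\tau$ and $\Phi_{\tau,t}$:
\[
\hat X(e)=\Phi^{B_R(e),-}_{0,\tau}(z)(e),\qquad\hat Y(e)=\Phi^{B_R(e),-}_{\tau-\ell,\tau}(\zero)(e),\qquad\hat\Phi(y)(e)=\Phi^{B_R(e),-}_{\tau,t}(y)(e).
\]

Let $\cU$ denote the updates in $(\tau,t]$, and let $S$ be the set of edges that are not $R$-coupled in $(\tau,t]$. For $e\notin S$, the value $\hat\Phi(y)(e)$ does not depend on $y$. This is a version of the update support of Lubetzky and Sly \cite{LS1}. Link two edges of $S$ if their distance is at most $5R$, and call the resulting components \emph{clusters}. For a cluster $\cC$ put $\bar\cC=\bigcup_{e\in\cC}B_R(e)$. The restrictions of $\hat X$ and $\hat Y$ to $\bar\cC$ are functions of the updates before time $\tau$ in $\bigcup_{e\in\cC}B_{2R}(e)$. These last sets are disjoint for distinct clusters.

A cluster is \emph{small} if its diameter is at most $R^2$. If $e$ lies in a cluster that is not small, then $S\cap B_{R^2}(e)$ contains $\lfloor R/20\rfloor$ edges at mutual distance greater than $2R$. Hence, by \eqref{theta},
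\begin{equation}\label{small}
\bP(e\text{ lies in a cluster that is not small})\le\big(t^Ce^{-c\sqrt t}\,\big)^{\lfloor R/20\rfloor},
\end{equation}
which is negligible.

Let $A$ be a subset of a box of radius $2R^2\le\tau^\gamma$. Let $\alpha_A$ and $\beta_A$ be the laws of $X_\tau|_A$ and $\hat Y|_A$. We claim that there is a function $g_A$ on $\{0,1\}^A$ such that
\begin{equation}\label{gA}
|g_A|\le\e,\qquad\beta_A(g_A)=0,\qquad\|\alpha_A-(1+g_A)\beta_A\|_{\rm TV}\text{ is negligible}.
\end{equation}
Indeed, Theorem \ref{tlocal} and \eqref{theta} give $|\alpha_A(\cdot)-\beta_A(\cdot)|\le\e_\tau\beta_A(\cdot)+3\eta_\tau$ on all events. Let $g$ be $\alpha_A/\beta_A-1$ truncated to $[-\e_\tau,\e_\tau]$, with $g=0$ where $\beta_A$ vanishes. Apply the last inequality to the events $\{\alpha_A>(1+\e_\tau)\beta_A\}$ and $\{\alpha_A<(1-\e_\tau)\beta_A\}$. It shows that $\alpha_A-(1+g)\beta_A$ has total absolute mass at most $6\eta_\tau$. So $|\beta_A(g)|\le6\eta_\tau$, and $g_A=g-\beta_A(g)$ satisfies \eqref{gA}.

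Fix an ordering of $E_n$, and call the first edge of a cluster its \emph{root}. Define
\[
G_e=\begin{cases}g_{\bar\cC}(\hat Y|_{\bar\cC})&\text{if $e$ is the root of a small cluster }\cC,\\0&\text{otherwise,}\end{cases}\qquad\qquad H_F=\prod_{e\in F}(1+G_e).
\]
Then $|G_e|\le\e$, and $G_e$ is a function of the updates in $B_{2R^2}(e)$ during $(\tau-\ell,t]$. Given $\cU$, the $G_e$ are independent and centered. In particular $H_F$ is a probability density, and tilting by it does not change the law of $\cU$.

\begin{lem}\label{ltilt}
Let $|f|\le1$ depend only on $B\subset E_n$. Let $B^+$ be the set of edges within distance $2R^2$ of $B$, and let $F\supset B^+$. Then
\[
\big|P_tf(z)-\bE[H_Ff(Y_t)]\big|\le C|B|e^{-ct^{9/8}}+4\sum_{e\in B^+}\delta_\ell(z,e).
\]
\end{lem}

\begin{proof}
We compare, in turn, $\bE f(X_t)$, $\bE f(\hat\Phi(\hat X))$, $\bE[H_Ff(\hat\Phi(\hat Y))]$ and $\bE[H_Ff(Y_t)]$.

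First, $X_\tau\in I_\tau$, so $\bP(X_t(e)\ne\hat\Phi(X_\tau)(e))$ is negligible by Lemma \ref{lshield}. Moreover $\bP(X_\tau(e)\ne\hat X(e))\le\delta_\ell(z,e)$. Summing the first bound over $B$ and the second over $B^+$ compares the first two expectations.

Next, condition on $\cU$. By \eqref{small} we may assume that all clusters meeting $B$ are small. Their roots lie in $F$, and their sets $\bar\cC$ are disjoint subsets of $B^+$. The function $f(\hat\Phi(y))$ depends only on the restrictions of $y$ to these sets. The restrictions of $\hat X$ are independent, and each has law within $\sum_{e\in\bar\cC}\delta_\ell(z,e)$ of $\alpha_{\bar\cC}$. Under the tilt by $H_F$, the restrictions of $\hat Y$ are independent with laws $(1+g_{\bar\cC})\beta_{\bar\cC}$. So \eqref{gA} compares the second and third expectations.

Finally, let $\mathcal D_e$ be the event that some edge of $B_R(e)$ is not $R$-coupled in $(\tau-\ell,\tau]$, or that the two configurations $\Phi^{B_R(e),\pm}_{\tau,t}(\hat Y)$ differ at $e$. Off $\mathcal D_e$ we have $\hat\Phi(\hat Y)(e)=Y_t(e)$. The event $\mathcal D_e$ has negligible probability by Lemma \ref{lcouple}, and it depends only on the updates in $B_{2R}(e)$. Given $\cU$, the factors $1+G_b$ with $|b-e|>2R^2$ have mean one, and are independent of each other and of the pair formed by $\mathcal D_e$ and the remaining factors. The product of the remaining factors is at most $(1+\e)^{t^C}\le2$. Hence $\bE[H_F;\mathcal D_e]\le2\bP(\mathcal D_e)$. Summing over $e\in B$ completes the proof.
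\end{proof}

\subsection{Time reversal and linearization}\label{sreverse}
We now condition the tilt on $Y_t$. The next lemma shows that this conditioning preserves locality.

\begin{lem}\label{lreverse}
The joint law of $Y_t$ and the updates in $(\tau-\ell,t]$ can be realized together with independent variables $(\zeta_e)_{e\in E_n}$, independent of $Y_t$, so that the following holds. For each $e$ there are an event $\mathcal B_e$ and an update sequence $\tilde\xi_e$, both determined by the restriction of $(Y_t,\zeta)$ to $B_{R^2}(e)$. The probability of $\mathcal B_e$ is negligible, and off $\mathcal B_e$ we have $\xi_e=\tilde\xi_e$ on $(\tau-\ell,t]$.
\end{lem}

\begin{proof}
Given the times and locations of the updates, the successive states of $Y$ form a Markov chain with initial law $\mu$ and with $\mu$-reversible transition kernels. Hence the trajectory of $Y$ together with its update times, read backwards from $t$, has the law of the FK-dynamics started from $Y_t\sim\mu$ and driven by a fresh update sequence $\xi'$.

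Given the trajectory and the update times, the original marks are independent. The mark of an update of $e$ is uniform on $[0,\pi_e]$ if the update leaves $e$ open in forward time, and uniform on $(\pi_e,1]$ otherwise. Here $\pi_e$ is evaluated at the time of the update. So we can generate each mark from one additional uniform variable. Let $\zeta_e$ consist of $\xi'_e$ and the additional variables for $e$.

In this construction, $\xi_e$ is a function of $\zeta_e$, of the backward trajectory at $e$, and of the values of $\pi_e$ at the updates of $e$. Define $\tilde\xi_e$ by the same rule, but run the backward chain in the box of radius $(2\ell)^{d+3}\le R^2$ around $e$, with the outside closed. Let $\mathcal B_e$ be the event that $(Y_t,e)$ is not $2\ell$-shielded for $\xi'$. The time interval has length at most $2\ell$, so $\tilde\xi_e=\xi_e$ off $\mathcal B_e$. Finally, $\bP(\mathcal B_e)=\mu(\delta_{2\ell}(\cdot,e))$ is negligible by \eqref{delta}.
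\end{proof}

Let $\tilde G_e$ be $G_e$ computed from $\tilde\xi$. It is bounded by $\e$ and depends only on $(Y_t,\zeta)$ in $B_{3R^2}(e)$. It equals $G_e$ unless $\mathcal B_b$ occurs for some $b\in B_{2R^2}(e)$. Define
\[
w_e(y)=\bE[\tilde G_e\mid Y_t=y],\qquad W_t=\sum_{e\in E_n}\big(w_e-\mu(w_e)\big).
\]
The function $w_e$ depends only on $B_{3R^2}(e)$ and is bounded by $\e$. Its mean is negligible, because $\bE G_e=0$. By Corollary \ref{cmix}(2),
\begin{equation}\label{varw}
\Var\Big(\sum_{e\in F}w_e\Big)\le t^C\e^2|F|\qquad\text{for all }F\subset E_n.
\end{equation}
The next lemma says that $W_t$ describes the law of $X_t$ to first order.

\begin{lem}\label{llinear}
Let $f\in\cL_t$ depend on $B_{t^\gamma}(b)$, and let $0\le v\le t$. Then
\[
\big|P_{t+v}f(z)-\mu(f)-\Cov(W_t,P_vf)\big|\le t^C\e^2+4\sum_{e\in B_{3t^\gamma}(b)}\delta_\ell(z,e).
\]
\end{lem}

\begin{proof}
By \eqref{fv}, $|P_vf-f_v|$ has negligible mean under the laws of both $X_t$ and $Y_t$. Apply Lemma \ref{ltilt} to $f_v$ with $F=B_{3t^\gamma}(b)$, and expand $H_F=1+\sum_{e\in F}G_e+O(|F|^2\e^2)$. Up to negligible errors, $\bE f_v(Y_t)$ equals $\mu(f)$, and $\bE[G_ef_v(Y_t)]$ equals $\mu(w_ef_v)$ and hence $\Cov(w_e,P_vf)$.

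It remains to add the terms with $e\notin F$. For these, $w_e$ and $f$ depend on sets at distance at least $|e-b|/2$. By Corollary \ref{cmix}(2), the sum $\sum_{e\notin F}|\Cov(w_e,P_vf)|$ is negligible.
\end{proof}

\subsection{The norm of \texorpdfstring{$W_t$}{W}}\label{snorm}
Define the amplitude
\[
a_t=a_t(z)=e^{\lambda t}\,\|W_t\|_2/\sqrt N.
\]

\begin{prop}\label{pamp}
For all $z$ and all $t\ge t_0$ we have $a_t\le C\sqrt{J(z)}$. Moreover $a_{t_*+s}-a_{t_*}\to0$ as $n\to\infty$, uniformly over $J(z)\le M$ and $|s|\le M$.
\end{prop}

\begin{proof}
Let $0\le v\le t/4$ and $\Theta=W_{t+v}-P_vW_t$. Let $w'_e$ be the local terms of $W_{t+v}$, and put $\ell'=\lceil(t+v)^2\rceil$. Take $f\in\cL_t$ depending on $B_{t^\gamma}(b)$, and $v'\in\{0,v\}$. By reversibility,
\[
\Cov(\Theta,P_{v'}f)=\Cov(W_{t+v},P_{v'}f)-\Cov(W_t,P_{v+v'}f).
\]
By Lemma \ref{llinear} at times $t+v$ and $t$, both terms approximate $P_{t+v+v'}f(z)-\mu(f)$. Therefore
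\[
|\Cov(\Theta,P_{v'}f)|\le t^C\e^2+4\sum_{e:\,|e-b|\le Ct^\gamma}\big(\delta_\ell(z,e)+\delta_{\ell'}(z,e)\big).
\]
The functions $w_b/\e$ and $w'_b/\e$ belong to $\cL_t$, since they are bounded by $1$ and depend on boxes of radius $Ct^{\gamma-1}$. Summing over $b$ and using the definition of $J$, we get
\begin{align*}
\|\Theta\|_2^2&=\sum_b\big(\Cov(\Theta,w'_b)-\Cov(\Theta,P_vw_b)\big)\\
&\le Nt^C\e\big(\e^2+J(z)e^{-c_0t^2}\big)\le NJ(z)e^{-2.9\lambda t}.
\end{align*}
Put $A_t(v)=e^{2\lambda(t+v)}\|P_vW_t\|_2^2/N$. Since $t+v\le1.25\,t$, the last bound gives
\begin{equation}\label{amprec}
\big|a_{t+v}-\sqrt{A_t(v)}\big|\le\sqrt{J(z)}\,e^{-\lambda t/5}\qquad(0\le v\le t/4).
\end{equation}

The function $W_t$ has mean zero. By the spectral theorem, $A_t(v)$ is a nonnegative combination of functions $e^{-\omega v}$ with $\omega\ge0$. It is therefore convex and nonincreasing in $v$, and $A_t(0)=a_t^2$. In particular $a_{t+v}\le a_t+\sqrt{J(z)}\,e^{-\lambda t/5}$. By \eqref{varw}, $a_{t_0}\le C$. Iterating along the times $(5/4)^kt_0$ proves the first claim.

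For the second claim take $t=0.9\,t_*$. Convexity gives $|A_t'(v)|\le A_t(0)/v\le CM/v$. Hence $A_t(0.1\,t_*+s)-A_t(0.1\,t_*)\to0$, and \eqref{amprec} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{tgauss}}\label{sclt}
Put $\kappa_n(z)=a_{t_*}(z)/\sqrt8$. Take any sequences $z=z_n$ and $s=s(n)$ with $J(z)\le M$ and $|s|\le M$, and let $t=t_*+s$. By Proposition \ref{pamp},
\[
\|W_t\|_2=a_te^{-\lambda s}=\sqrt8\,\kappa_n(z)e^{-\lambda s}+o(1),
\]
and this is bounded. Passing to a subsequence, we may assume that $\|W_t\|_2\to\sigma\in[0,\infty)$. It suffices to show that $d_n(z,t)\to\erf(\sigma/\sqrt8)$.

We have $N=e^{2\lambda t+O(1)}$. So negligible quantities are smaller than every power of $1/N$, and $N\e^2\le e^{Ct^{3/4}}$. Also $\sum_e\delta_\ell(z,e)\le NMe^{-c_0t^2}\to0$. By Lemma \ref{ltilt} with $B=F=E_n$, the law of $X_t$ is within $o(1)$ in total variation of the measure with density $\bE[H_{E_n}\mid Y_t]$ with respect to $\mu$.

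\smallskip\noindent\emph{Step 1: removing corridors.}
Choose boxes $Q_i$ of radius $\exp(t^{7/8})$, at mutual distance greater than $10R^2$, such that the set $F_0$ of uncovered edges has $|F_0|\le N\exp(-t^{7/8}/2)$. A regular array of boxes does this, because $n\ge e^{ct}$. Then $t^C\e^2|F_0|\to0$. Let $H'=\prod_iH_{Q_i}$. By conditional independence given $\cU$,
\[
\bE|H_{E_n}-H'|=\bE|H_{F_0}-1|\le\big((1+\e^2)^{|F_0|}-1\big)^{1/2}\to0.
\]
Thus $h=\bE[H'\mid Y_t]$ has mean one and satisfies
\begin{equation}\label{dh}
d_n(z,t)=\tfrac12\bE|h-1|+o(1).
\end{equation}

\smallskip\noindent\emph{Step 2: a lower bound by a product.}
Use the construction of Lemma \ref{lreverse}. Put $\tilde H_i=\prod_{e\in Q_i}(1+\tilde G_e)$ and $h_i=\bE[\tilde H_i\mid Y_t]$. Both lie in $[\frac12,2]$, since $|Q_i|\e=N^{-1/2+o(1)}$. The variable $\tilde H_i$ depends only on $(Y_t,\zeta)$ within distance $3R^2$ of $Q_i$. These regions are disjoint, and each box $B_{R^2}(e)$ meets at most one of them. Hence
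\[
\bE\Big[\prod_i\tilde H_i\,\Big|\,Y_t\Big]=\prod_ih_i,\qquad\bE\Big[\prod_i\tilde H_i\,;\,\mathcal B_e\,\Big|\,Y_t\Big]\le4\,\bP(\mathcal B_e\mid Y_t)\prod_ih_i.
\]
Now $H'\ge0$, and $H'=\prod_i\tilde H_i$ when no $\mathcal B_e$ occurs. It follows that
\begin{equation}\label{hlower}
h\ge\Big(1-4\sum_e\bP(\mathcal B_e\mid Y_t)\Big)\prod_ih_i.
\end{equation}
The first factor tends to $1$ in probability.

\smallskip\noindent\emph{Step 3: the central limit theorem.}
Expanding the product gives, uniformly in $i$ and $Y_t$,
\[
h_i-1=\sum_{e\in Q_i}w_e+O(N^{-1+o(1)}),\qquad|h_i-1|\le N^{-1/2+o(1)}.
\]
Since $\bE H_{Q_i}=1$, the mean of $h_i-1$ is negligible. Covariances between different boxes are negligible by Corollary \ref{cmix}(2). Using also \eqref{varw} for $F_0$, we obtain
\[
\sum_i\Var h_i=\sum_i\Var\Big(\sum_{e\in Q_i}w_e\Big)+O(N^{-1/2+o(1)})=\|W_t\|_2^2+o(1)\longrightarrow\sigma^2.
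\]
By Corollary \ref{cmix}(3), the $h_i$ can be coupled, with probability $1-o(1)$, to independent variables with the same marginals. Lindeberg's theorem shows that $\sum_i(h_i-1)$ converges in law to $\sigma Z$, where $Z$ is standard normal. Chebyshev's inequality gives $\sum_i(h_i-1)^2\to\sigma^2$ in probability, and then $\sum_i|h_i-1|^3\to0$ in probability. Taking logarithms, we find that $\prod_ih_i$ converges in law to $\Xi=e^{\sigma Z-\sigma^2/2}$.

\smallskip\noindent\emph{Step 4: conclusion.}
By \eqref{hlower} and Fatou's lemma,
\[
\liminf\bE(h-1)_+\ge\bE(\Xi-1)_+,\qquad\liminf\bE\min(h,1)\ge\bE\min(\Xi,1).
\]
Because $h$ has mean one, $\frac12\bE|h-1|=\bE(h-1)_+=1-\bE\min(h,1)$. The same identities hold for $\Xi$. The two inequalities therefore give
\[
\tfrac12\bE|h-1|\longrightarrow\tfrac12\bE|\Xi-1|=\bP(|Z|\le\sigma/2)=\erf(\sigma/\sqrt8).
\]
With \eqref{dh}, this proves the theorem.\qed

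\section{Proof of the main results}\label{smain}

\subsection{Comparison with infinite volume}
To replace $t_*$ by $t_n$ we need $\lambda(n)-\lambda_\infty=o(1/\log n)$. The first half of the next proof compares two tori, in the spirit of \cite[Lemma 4.3]{LS1}.

\begin{prop}\label{pgap}
We have $|\lambda(n)-\lambda_\infty|\le Cn^{-1/8}$. In particular $\lambda_\infty>0$.
\end{prop}

\begin{proof}
Fix $e$. On the torus of side $n$, let $f(x)=x(e)-\mu(x(e))$ and
\[
\chi_n(v)=\|P_vf\|_2^2=\Cov(Y_0(e),Y_{2v}(e)).
\]
Then $\chi_n(v)\le e^{-2\lambda(n)v}$. In the other direction,
\[
e^{-\lambda v}\big(\psi(\one)-\psi(\zero)\big)=\bE\big[\psi(\Phi_{0,v}(\one))-\psi(\Phi_{0,v}(\zero))\big]\le\big(\psi(\one)-\psi(\zero)\big)Nm(v),
\]
so $m(v)\ge e^{-\lambda v}/N$. Lemma \ref{lsmooth} with $u=t$ gives $m(t+T)\le2e^T\chi_n(t)^{1/2}+2\eta_t$, where $T=t^{3/4}$. Take $t=\sqrt n$, and apply these bounds on the torus of side $n'\in[n,n^2]$. We get
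\begin{equation}\label{chi}
e^{-2\lambda(n')t-6T}\le\chi_{n'}(t)\le e^{-2\lambda(n')t}.
\end{equation}

By \eqref{theta}, on every torus of side at least $n$, the restriction of $Y_v$ to $B_{n/4}(e)$ is the same function of the updates in $B_{n/3}(e)$, except with probability $Ce^{-cn}$. Hence $|\chi_n(t)-\chi_{n'}(t)|\le Ce^{-cn}$, and \eqref{chi} gives $|\lambda(n)-\lambda(n')|\le4n^{-1/8}$. Chaining along $n,n^2,n^4,\dots$ shows that $\lambda(n)$ has a limit $\bar\lambda\ge c$, and that $|\lambda(n)-\bar\lambda|\le Cn^{-1/8}$.

It remains to show that $\bar\lambda=\lambda_\infty$. Letting the side of the larger torus tend to infinity above, we see that the marginals of $\mu$ and $\phi$ on $B_{n/4}(e)$ are within $Ce^{-cn}$. By Lemma \ref{larm}, under either measure $\pi_b$ is determined by the configuration in $B_{n/8}(b)$, except with probability $Ce^{-cn}$. So every $g$ that is bounded by $1$ and depends only on $Q=B_{n/8}(e)$ satisfies
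\begin{equation}\label{forms}
|\mathcal E_\mu(g)-\mathcal E_\phi(g)|+|\Var_\mu g-\Var_\phi g|\le Ce^{-cn}.
\end{equation}
Fixing $g$ and letting $n\to\infty$ gives $\bar\lambda\le\lambda_\infty$.

Conversely, let $g_v(y)=\bE f(\Phi^{Q,-}_{0,v}(y))$. By \eqref{eqloc}, $\|P_vf-g_v\|_2\le Ce^{-cn}$ for all $v$. Since $\mathcal E_\mu(\cdot)\le N\|\cdot\|_2^2$, the Dirichlet forms of $P_vf$ and $g_v$ also differ by at most $Ce^{-cn}$. So \eqref{forms} and the definition of $\lambda_\infty$ give
\[
-\chi_n'(v)=2\mathcal E_\mu(P_vf)\ge2\lambda_\infty\chi_n(v)-Ce^{-cn}.
\]
Hence $\chi_n(t)\le e^{-2\lambda_\infty t}+Cte^{-cn}$. Comparing with \eqref{chi} at $t=\sqrt n$ gives $\bar\lambda\ge\lambda_\infty$.
\end{proof}

\subsection{Proof of Theorems \ref{tmain} and \ref{tprofile}}
By Proposition \ref{pgap}, $\lambda\to\lambda_\infty$ and $t_*-t_n\to\frac{\log d}{2\lambda_\infty}$. A convergent shift of time only changes the constants $\kappa_\pm$, so we may prove Theorem \ref{tmain} with $t_*$ in place of $t_n$.

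For the upper bound, let $x\in\Omega_n$. The Markov property and convexity give
\[
d_n(x,t_*+s)\le\bE_x\,d_n(X_{T_0},\,t_*+s-T_0).
\]
By \eqref{Iprop} and \eqref{Jbound}, $\bE_xJ(X_{T_0})\le C$ uniformly in $x$. Apply Theorem \ref{tgauss} on the event $\{J(X_{T_0})\le M\}$. Since $u\mapsto\erf(\sqrt u)$ is concave, Jensen's inequality gives
\[
d_n(t_*+s)\le\max_x\bE_x\erf\big(C\sqrt{J(X_{T_0})}\,e^{-\lambda s}\big)+\frac CM+o(1)\le\erf\big(C'e^{-\lambda s}\big)+\frac CM+o(1).
\]
Now let $n\to\infty$ and then $M\to\infty$.

For the lower bound, take $z$ from Proposition \ref{plower}. Theorem \ref{tgauss} at $s=-s_0$ gives $\erf(\kappa_n(z)e^{\lambda s_0})\ge\frac12-o(1)$, so $\kappa_n(z)\ge c$ for large $n$. Applying Theorem \ref{tgauss} again, for every $s$,
\[
d_n(t_*+s)\ge d_n(z,t_*+s)\ge\erf(ce^{-\lambda s})-o(1).
\]
This proves Theorem \ref{tmain}.

If $p<p_c$, we may take $z=\zero$, so $c\le\kappa_n(\zero)\le C$ for large $n$. The sequence $s_n=t_*-t_n+\lambda^{-1}\log\kappa_n(\zero)$ is then bounded. Theorem \ref{tgauss} gives $d_n(\zero,t_n+s_n+s)=\erf(e^{-\lambda s})+o(1)$, which proves Theorem \ref{tprofile}.\qed

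\section{Appendix}

We prove the two lemmas of Section \ref{sburn}. The first is a coarse-graining argument of the kind introduced by Pisztora \cite{Pi}. It uses two published facts.
\begin{itemize}
\item For $p<p_c$, the $\phi^1_{B_L(v)}$-probability that $v$ is joined to $\partial B_L(v)$ is at most $Ce^{-cL}$ \cite{DRT}.
\item Let $S\subset\Z^d$ be a finite connected set of vertices. Let $\partial S$ be the set of vertices outside $S$ that are adjacent to $S$ and are joined to infinity in the complement of $S$. Then $\partial S$ is connected for $\ell^\infty$-adjacency \cite{DP,Ti}.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{larm}]
We may assume that $B=B_\ell(e)$ is a copy of a box of $\Z^d$.

\smallskip\noindent\emph{Step 1: two arms at equilibrium.}
Let $x^+$ and $x^-$ agree with $x$ on $B$ and be open, respectively closed, elsewhere. The functions $x\mapsto\pi_e(x^\pm)$ are increasing, and their difference is $p-p^*>0$ times the indicator of $\Arm_\ell(e)$. Hence, by \eqref{wsm},
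\begin{equation}\label{armeq}
(p-p^*)\,\mu(\Arm_\ell(e))\le\phi^1_B(e\text{ is open})-\phi^0_B(e\text{ is open})\le Ce^{-c\ell}.
\end{equation}

\smallskip\noindent\emph{Step 2: local uniqueness.}
Let $M\ge2$ and $L$ be integers. A \emph{crossing cluster at $v$} is a connected component of the configuration in $B_{ML}(v)$ that meets both $B_L(v)$ and $\partial B_{ML}(v)$. Suppose there are two of them. Join them by a lattice path in $B_L(v)$ of length at most $2dL$, chosen as a fixed function of its endpoints, and open the edges of the path one at a time. At some step an edge $b$ is about to merge two components that both reach $\partial B_{ML}(v)$. Just before that step, the configuration lies in $\Arm_{(M-1)L}(b)$.

Finite energy gives $\mu(x:x\cup F\in A)\le(p^*)^{-|F|}\mu(A)$ for every set of edges $F$ and every event $A$. By \eqref{armeq}, the $\mu$-probability of two crossing clusters at $v$ is therefore at most
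\[
CL^{2d+1}(p^*)^{-2dL}e^{-c(M-1)L}.
\]
Fix $M$ so that this decays exponentially in $L$.

\smallskip\noindent\emph{Step 3: good vertices.}
We will take $T_0=L$. Call a vertex $v$ \emph{good} if all edges of $B_{ML+1}(v)$ are $L$-coupled in $(-L,0]$ and $Y_0$ has the following property:
\begin{itemize}
\item if $p<p_c$, then $v$ is not joined to $\partial B_L(v)$;
\item if $p>p_c$, then $B_{L-1}(v)$ is joined to $\partial B_{ML+1}(v)$, and there is exactly one crossing cluster $\mathcal K_v$ at $v$.
\end{itemize}
Other vertices are \emph{bad}. Whether $v$ is good depends only on the updates in $B_{(M+2)L}(v)$.

The probability that a given cube of side $L$ contains a bad vertex tends to $0$ as $n\to\infty$ and then $L\to\infty$. Indeed, every requirement except the existence of a crossing fails with probability exponentially small in $L$, by \eqref{theta}, Step 2 and \cite{DRT}. For existence, there are $O(1)$ boxes of radius $L/2$ such that $B_{L-1}(v)$ contains one of them for every $v$ in the cube. When $p>p_c$, each of these boxes meets an infinite cluster with $\phi$-probability tending to $1$.

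Let $S$ consist of the vertices within distance $\ell/3$ of $e$, together with all bad vertices attached to them by nearest-neighbor paths of bad vertices. Tile $\Z^d$ by cubes of side $L$. If $S$ reaches distance $2\ell/3$ from $e$, there is a self-avoiding path of $k=\lfloor c\ell/L\rfloor$ adjacent cubes, each containing a bad vertex. There are at most $\ell^dC^k$ such paths. In each of them, a fraction of the cubes, depending only on $M$ and $d$, are independent. Fix $L$ large. Then, except with probability $Ce^{-c\ell}$, the set $S$ lies within distance $2\ell/3$ of $e$.

\smallskip\noindent\emph{Step 4: conclusion.}
We may assume $\ell\ge10ML$ and that $S$ lies within distance $2\ell/3$ of $e$. All vertices of $\partial S$ are good. Suppose that $x\in I_0\cap\Arm_\ell(e)$. Each of the two arms passes through a vertex $v\in\partial S$ and continues to $\partial B$.

If $p<p_c$, then $x\le\Phi_{-L,0}(\one)=Y_0$ on $B_{ML+1}(v)$. This contradicts the goodness of $v$.

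If $p>p_c$, then $x=Y_0$ on $B_{ML+1}(v)$ for every $v\in\partial S$. Let $v,v'\in\partial S$ be $\ell^\infty$-neighbors. An open path from $B_{L-1}(v')$ to $\partial B_{ML+1}(v')$ starts in both $B_L(v)$ and $B_L(v')$, and reaches distance $ML$ from both $v$ and $v'$. Its first vertex therefore lies in both $\mathcal K_v$ and $\mathcal K_{v'}$. Hence $\bigcup_{v\in\partial S}\mathcal K_v$ is connected in $x\cap B\setminus\{e\}$. Both arms meet this set, so the endpoints of $e$ are joined in $x\cap B\setminus\{e\}$. This contradicts $x\in\Arm_\ell(e)$.
\end{proof}

The second lemma is a disagreement-propagation bound, as in \cite{BS,GS}.

\begin{proof}[Proof of Lemma \ref{lshield}]
Let $B=B_{\ell^{d+3}}(e)$. Let $I_{v-}$ be defined like $I_v$, using the updates in $(v-T_0,v)$. Consider the updates of edges $b\in B$ at times $v\in(0,\ell]$ for which $I_{v-}$ meets $\Arm_\ell(b)$. By Lemma \ref{larm} and the Mecke formula, their expected number is at most $C\ell|B|e^{-c\ell}$. Assume there are none.

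Let $x\in I_0$. Call an edge \emph{infected} if the three chains $\Phi_{0,\cdot}(x)$ and $\Phi^{B,\pm}_{0,\cdot}(x)$ do not all agree there. At time $0$ no edge of $B$ is infected. Just before an update of $b\in B$, the first chain lies outside $\Arm_\ell(b)$. So the three chains can give different values to $\pi_b$ only if $B_\ell(b)$ contains an infected edge. If that edge lies in $B$, it became infected at an earlier update at which the three values were not all equal.

Consequently, if $(x,e)$ is not $\ell$-shielded, there are updates of edges $b_1=e,b_2,\dots,b_k$ at times $\ell\ge v_1>\dots>v_k>0$, where $k=\ell^{d+2}$ and $b_{i+1}\in B_\ell(b_i)$. This event does not involve $x$. Its probability is at most $(C\ell^d\cdot\ell)^k/k!\le(C/\ell)^k$.
\end{proof}

\end{document}
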